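# Logarithmic corrections for the planar Ising model with beta distributed bonds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Letac and Piccioni (2012) found the laws of certain random continued fractions by giving the coefficients beta distributions of the second kind, whose parameters are permuted by a hidden symmetry. We study the Ising model on $\mathbb Z^2$ with independent couplings $J$ such that $\sinh^2 2J$ has such a distribution. Near the self-dual point $\beta=1$ we prove that the quenched correlation length is at least $c\,|\beta-1|^{-1}\big|\log|\beta-1|\big|^{1/2}$. Thus bond disorder destroys Onsager's law, by at least the factor predicted by Dotsenko and Dotsenko (1983). The matching upper bound is not proved. At $\beta=1$ we also determine the limiting Lyapunov spectrum and its exact logarithmic correction.

## 1 Introduction

For $a,b>0$ let $\beta^{(2)}_{a,b}$ be the law on $(0,\infty)$ with density proportional to $w^{a-1}(1+w)^{-a-b}$. Let $\nu_0$ be the law of $J>0$ when $\sinh^22J\sim\beta^{(2)}_{1/4,1/4}$. Equivalently, $t=2J$ has density
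$$\frac{1}{N_0\sqrt{\sinh t}},\qquad N_0=\frac{\Gamma(1/4)^2}{2\sqrt\pi}.$$
This law is invariant under the duality $J\mapsto J^*$ defined by $\sinh2J\,\sinh2J^*=1$.

Call a law $\nu$ *admissible* if $d\nu/d\nu_0\in L^p(\nu_0)$ for some $p>1$. Then $|\log\sinh2J|$ has an exponential moment, and the relative entropy $H(\nu)=\int\log(d\nu/d\nu_0)\,d\nu$ is finite.

Give the edges of $\mathbb Z^2$ independent couplings of law $\nu$. Let $\langle\cdot\rangle$ be the free Ising state with weight $\exp\sum J_{ab}\sigma_a\sigma_b$. By Griffiths' inequality and the subadditive ergodic theorem, the *mass*
$$\mu(\nu)=\lim_{\ell\to\infty}-\frac1\ell\log\langle\sigma_0\sigma_{(\ell,0)}\rangle$$
exists almost surely and is deterministic.

For $\beta>0$ let $\nu_\beta$ be the law of $\beta J$ when $J\sim\nu_0$. The correlation length $\xi(\beta)\in(0,\infty]$ is $1/\mu(\nu_\beta)$ for $\beta\le1$. For $\beta>1$ it is that of the dual model, $1/\mu(\nu_\beta^*)$.

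The law $\nu_0$ resembles those in Letac and Piccioni (2012). They compose random Moebius maps with $\beta^{(2)}$ coefficients, and Thomae's formula shows that each step only permutes parameters. The same phenomenon occurs for Ising bonds. Let $R_{ij}(t)$ act by $\begin{pmatrix}\cosh t&\sinh t\\ \sinh t&\cosh t\end{pmatrix}$ on the coordinates $i,j$ of $\mathbb R^3$. The star-triangle transformation is the bijection $t\mapsto t'$ of $(0,\infty)^3$ defined by
$$R_{12}(t_1)R_{23}(t_2)R_{12}(t_3)=R_{23}(t_3')R_{12}(t_2')R_{23}(t_1').$$

**Basic identity.** *Let the $t_i$ be independent with $\sinh^2t_i\sim\beta^{(2)}_{a_i,\,1/2-a_i}$, where $a_2=a_1+a_3$. Then $t'$ has the same law as $t$.*

Indeed, the Haar measure of $SO(2,1)$ is $\sinh t_2\,dt=\sinh t_2'\,dt'$. With respect to it the product $M$ has density proportional to $M_{13}^{2a_1-1}M_{31}^{2a_3-1}$, in either factorization. Invariance of Haar measure therefore takes the place of Thomae's formula. We shall use it for a whole cylinder of bonds at once.

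**Does disorder change the critical behavior?** Without disorder, Onsager's solution gives $\xi\asymp|\beta-\beta_c|^{-1}$. The criterion of Harris (1974) does not say whether random bonds alter this law, because the planar Ising model is its marginal case. Nonrigorous renormalization arguments (Dotsenko and Dotsenko (1983), Shankar (1987), Ludwig (1990)) predict
$$\xi\asymp|\beta-\beta_c|^{-1}\,\big|\log|\beta-\beta_c|\big|^{1/2}.\tag{1}$$

On the rigorous side, Chayes, Chayes, Fisher and Spencer (1986) show that the exponent of a finite-size correlation length is at least 1. This is compatible with Onsager's law. Mahfouf (2025) proves conformal invariance when the disorder vanishes as the system grows. For sufficiently weak fixed disorder, OpenAI (2026a) obtains quenched $\mathrm{SLE}_3$ limits. OpenAI (2026b) obtains logarithmic fluctuations of the critical spin correlation, assuming certain deterministic estimates. These last two results concern the critical point itself. We know of no i.i.d. law for which a logarithmic correction to the correlation length has been proved.

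**The logarithmic corrections.** Our main result, Theorem 6.2, states that every admissible law satisfies
$$\mu^2\log(2/\mu)\le C\,H(\nu),\qquad \mu=\min(\mu(\nu),1),$$
with an absolute constant $C$. Since $H(\nu_\beta)=O((\beta-1)^2)$, this proves the lower bound in (1) for our model, on both sides of $\beta=1$. The disorder is fixed and is not small. We prove no upper bound on $\xi$, and the value $+\infty$ is allowed.

At $\beta=1$ we obtain a two-sided statement. By Theorem 6.4 the Lyapunov exponent of relative rank $\tau$ on a wide cylinder tends to an explicit function $\lambda(\tau)$, and
$$\lambda(\tau)=\pi\tau\Big(1+\frac{1+o(1)}{2\log(1/\tau)}\Big)\qquad(\tau\downarrow0).\tag{2}$$
The pure critical model has $\lambda(\tau)=\pi\tau+O(\tau^3)$.

**Borrowed tools.** The passage from two Ising copies to a height function is known; see Dubédat (2011) and Boutillier and de Tilière (2014). So is the link with orthogonal total positivity; see Galashin and Pylyavskyy (2020). Our change of variables is in the spirit of Dumitriu and Edelman (2002). The entropy functional resembles that of the Toda chain in Spohn (2020), and it was suggested by the dimer spectral curves of Kenyon and Okounkov (2006). Duits and Van Peski (2025) study a dimer disorder that is likewise preserved by local moves.

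Section 2 encodes the model by paths. Section 3 expands the path matrix in a continued fraction and takes its roots as coordinates. Section 4 deduces an entropy inequality, and Section 5 finds its optimal test function. Section 6 contains the two theorems. Until Theorem 6.2, constants $C$ may depend on $\nu$, and constants $C_m$ may also depend on the width $m$.

## 2 Paths on a cylinder

### 2.1 The grid

Let $m$ be a multiple of 4 and let $n$ be even. On a cylinder draw $m$ vertical lines $i\in\mathbb Z/m\mathbb Z$, called *wires*, and $n$ horizontal circles $k=1,\dots,n$, called *rings*. The face $(k,i)$, for $0\le k\le n$, lies between rings $k,k+1$ and wires $i,i+1$. It is black if $k+i$ is odd and white otherwise.

Join the two black faces at the crossing $(k,i)$ by an edge with coupling $J_{ki}$. This gives a square lattice wrapped diagonally around the cylinder. Define $t_{ki}>0$ by
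$$s_{ki}=\sinh t_{ki}=(\sinh2J_{ki})^{(-1)^{k+i}}.$$
The sum of $\log s_{ki}$ over two adjacent crossings has mean zero.

A *configuration* is a set of occupied segments of the grid. At each crossing, as many of the left and bottom segments must be occupied as of the right and top ones. A crossing has weight $1$ if it is empty or full, $\sinh t$ if a single path goes straight through it, and $\cosh t$ if a single path turns.

The number $j$ of occupied wires is the same in every row. Let $I,I'$ be the occupied sets at the bottom and the top. Let $q$ be the number of occupied segments between wires $m$ and $1$. For boundary weights $\alpha,\alpha'$ put
$$Z_j(x)=\sum\alpha_I\,\alpha'_{I'}\,e^{-qx}\prod(\text{weights of the crossings}).$$
Write $Y(x)$ for $Z_{m/2}(x)$ when $\alpha=\alpha'$ is the indicator that exactly one wire of each pair $\{2i-1,2i\}$ is occupied.

Define a height on the faces as follows. A step to the right changes it by $-1$ across an occupied segment and by $+1$ otherwise. A step upward changes it by $+1$ across an occupied segment and by $-1$ otherwise. Its period around the cylinder is $m-2j$.

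Put $\Pi=\prod_{k+i\text{ odd}}\sinh2J_{ki}$. Inspection of the six cases shows that $\Pi$ times the weight of a configuration is the product over crossings of
$$\begin{cases}1&\text{if the two black heights differ,}\\ \sinh2J&\text{if the two white heights differ,}\\ \cosh 2J&\text{otherwise.}\end{cases}\tag{3}$$
Let $P$ be the set of edges of the second kind. The heights at $(0,0)$ and $(n,0)$ differ by $2q-n$. Hence the number of edges of $P$ on wire 1 has the parity of $q-n/2$. Up to a global sign, replacing $x=0$ by $x=\mathrm i\pi$ therefore amounts to replacing $J$ by $-J$ on wire 1 in (3).

Let $\mathcal Z$ be the Ising partition function with free ends. Let $\mathcal Z^-$ be the same function after this change of signs.

**Lemma 2.1.** *We have $|Y(\mathrm i\pi)|/Y(0)=(\mathcal Z^-/\mathcal Z)^2$. For $\alpha=\alpha'=1$ we also have*
$$Z_{m/2+1}(0)\le C_m\,Y(0)\max_{a,b}\langle\sigma_a\sigma_b\rangle,$$
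*where $a$ is in the bottom row and $b$ is in the top row.*

**Proof.** Take two copies $\sigma,\sigma'$, the second with couplings $\epsilon_eJ_e$, where $\epsilon_e=\pm1$. Put $\varsigma=\sigma\sigma'$ and $E(\varsigma)=\{ab:\epsilon_{ab}\varsigma_a\varsigma_b=1\}$. Expanding and summing over $\sigma$ gives, for a set $S$ of sites,
$$\mathcal Z^\epsilon\mathcal Z\,\langle\sigma_S\rangle=2^{\#\text{sites}}\sum_{\varsigma}\ \sum_{P\subset E(\varsigma),\ \partial P=S}\ \prod_{P}\sinh2J_e\prod_{E(\varsigma)\setminus P}\cosh2J_e.\tag{4}$$

First let $\epsilon=1$ and $S=\emptyset$. Then $P$ is the contour set of a spin assignment on the white faces that is constant at each end. Read black spins as $0,2$ and white spins as $1,3$ modulo 4. At no crossing do both pairs differ, so these values lift to the height of a configuration counted by $Y$. This correspondence is a bijection, and $\mathcal Z^2=2^{\#\text{sites}}\Pi Y(0)$. The expansion holds for couplings of either sign, which gives the first claim.

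Now take a configuration with $j=m/2+1$. Define its height $h$ on columns $1,\dots,m$ with $h(0,1)=0$, and put $\varsigma=(-1)^{h/2}$ on black faces. The period is $-2$, so $(\varsigma,P)$ is a term of (4) with $\epsilon=-1$ on wire 1. Each term arises at most twice.

A site has odd degree in $P$ exactly when it lies in an end row and its two wires are both occupied or both empty. There is an odd number of such sites at each end. The random-cluster representation then gives $\langle\sigma_S\rangle\le\sum_{a,b}\langle\sigma_a\sigma_b\rangle$ and $\mathcal Z^-\le\mathcal Z$. Summing over $S$ ends the proof. $\square$

### 2.2 Growth rates

**Lemma 2.2.** *For nonzero nonnegative boundary weights and real $x$, almost surely*
$$n^{-1}\log Z_j(x)\to V_j(x)-x/2\qquad(n\to\infty),$$
*where $V_j$ is deterministic and does not depend on the boundary weights. Moreover:*

1. *$V_j(x)=V_j(-x)=V_{m-j}(x)$.*
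2. *$V_j(x)-x/2\to0$ as $x\to+\infty$, and $\log Z_j(+\infty)=o(n)$ for positive boundary weights.*
3. *$V_j(0)\le Cm$, and $V_j(0)/m\to0$ when $m\to\infty$ and $j/m\to0$.*

**Proof.** The transfer matrix of a ring is nonnegative and irreducible, with positive diagonal and a fixed pattern of zeros. Its nonzero entries have integrable logarithms. The limit is therefore the top Lyapunov exponent, which is $\inf_n n^{-1}\mathbb E\log Z_j(x)$ for $\alpha=\alpha'=1$.

Exchanging occupied and empty segments gives $V_{m-j}(x)=V_j(-x)$. The reflection $h(k,i)\mapsto h(k,-i)$ preserves (3), the law of the couplings and $q$, and it changes $j$ into $m-j$. The growth rate of $\Pi$ is unchanged. This proves 1.

At $x=+\infty$ paths can only move to the right, so the transfer matrices are triangular. The logarithms of their diagonal entries have mean zero over two rings. Their exponent is thus zero. Exchanging the infima over $n$ and $x$ proves 2.

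For 3, fix the state below one ring. At most $2\binom mj$ configurations of the ring are possible, and each has weight at most $\prod\cosh t$. This gives the first bound. Next cut the ring into blocks of even length $b$. All but $2j$ blocks meet no occupied wire and have weight $1$ or $\prod s$. By uniform integrability the other blocks contribute $o(m)$ to the expected logarithm. Hence $\limsup V_j(0)/m\le b^{-1}\mathbb E|\sum_{\text{block}}\log s|$, which tends to zero as $b\to\infty$. $\square$

## 3 The continued fraction. The root parameterization

### 3.1 Roots and norming constants

Cut the cylinder between wires $m$ and $1$. Regard each crossing as the linear map $\begin{pmatrix}\cosh t&\sinh t\\ \sinh t&\cosh t\end{pmatrix}$ from (left, bottom) to (top, right). Composing these maps gives
$$M(t)=\begin{pmatrix}A&B\\ B'&D\end{pmatrix}\quad\text{on }\mathbb R^n\oplus\mathbb R^m,$$
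with $A$ and $D$ lower triangular. It preserves the diagonal form $\eta$ with sign $(-1)^k$ on ring $k$ and $(-1)^{i-1}$ on wire $i$.

Order the inputs as rings $n,\dots,1$ followed by the wires. Order the outputs as the wires followed by rings $n,\dots,1$. By the Cauchy–Binet formula, each minor of $M$ is then the total weight of the configurations with the corresponding boundary.

In $\mathbb R^m$ we use the basis
$$v_i=\frac{e_{2i-1}+e_{2i}}{\sqrt2},\qquad v_{m+1-i}=\frac{e_{2i-1}-e_{2i}}{\sqrt2}\qquad(1\le i\le m/2).$$
Here $\eta(v_i,v_{i'})$ is $1$ if $i+i'=m+1$ and $0$ otherwise. The nonzero Plücker coordinates of $v_1\wedge\dots\wedge v_j$ have a common sign.

Let $K_0$ be the exponential of the adjacency matrix of the path $1,\dots,m$. It is an isometry of $\eta$ with all minors positive. Let $K$ range over a small closed ball $\mathcal K$ of isometries around $K_0$, and put
$$\widehat M=(1\oplus K_0)\,M(t)\,(1\oplus K).$$

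Perform Gaussian elimination on $\widehat M$ with the successive pivots $v_1,\dots,v_m$. Let $\delta_j$ be the $j$th pivot. Let $b_j$ and $\delta_j b_j'$ be the ring parts of its column and of its row. The ring blocks
$$A_0=A,\qquad A_j=A_{j-1}-b_jb_j'$$
are the convergents of a matrix continued fraction. Put $p_j(z)=\det(z-A_j)$.

In Sections 3 and 4, the boundary weights of $Z_j$ are the absolute values of the Plücker coordinates of $Kv_1\wedge\dots\wedge Kv_j$ and $K_0v_1\wedge\dots\wedge K_0v_j$. They are bounded away from $0$ and $\infty$. In particular $\delta_1\cdots\delta_j=Z_j(+\infty)>0$.

**Lemma 3.1.** *The eigenvalues of $A_j$ have the form $z_{j,r}=(-1)^je^{x_{j,r}}$ with $x_{j,r}$ real. They are simple for $0<j<m$, and those of $A_{m-j}$ are their inverses. Moreover*
$$Z_j(x)=Z_j(+\infty)\prod_{r=1}^n\big(1+e^{x_{j,r}-x}\big).\tag{5}$$
*A factorization of the form (5) also holds for $Y$.*

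**Proof.** By the Schur complement formula, $Z_j(+\infty)$ times a minor of $(-1)^jA_j$ is the total weight of the configurations with prescribed ring inputs and outputs. The sign comes from moving $j$ wires past the rings. So all these minors are nonnegative, and summing the principal ones gives (5).

For $a\in\mathbb R^n$ there is $v\in\langle v_1,\dots,v_j\rangle$ such that $\widehat M(a+v)\in A_ja+\langle v_{j+1},\dots,v_m\rangle$. Pairing this with the same relation for $m-j$ gives $\eta(A_ja,A_{m-j}a')=\eta(a,a')$. Hence $A_j$ is invertible and the two spectra are inverse to each other.

A totally nonnegative invertible matrix has positive eigenvalues, and they are simple if its entries are positive (Gantmacher and Krein (2002)). For $0<j<m$ the entries are positive. To see this, let the entering path turn up wire 1, start the other paths on the last $j$ wires, and let the last one leave by the prescribed ring.

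Apart from simplicity, the proof also applies with $K=K_0=1$, which gives $Y$. $\square$

We put $x_{0,k}=\log A_{kk}$ and order the other *roots* $x_{j,r}$ decreasingly in $r$. For $0<j<m$, replace the row $v_j$ of $\widehat M$ by $v_j+\epsilon v_{j+1}$, and let $y_{j,r}$ be the derivative of $x_{j,r}$ at $\epsilon=0$. Define $y'_{j,r}$ in the same way with columns.

**Lemma 3.2.** *We have $|y_{j,r}|,|y'_{j,r}|\le C_m$, and*
$$|y_{j,r}\,y'_{j,r}|=\frac{\delta_{j+1}}{\delta_j}\,\frac{|p_{j-1}(z)\,p_{j+1}(z)|}{z^2\,p_j'(z)^2},\qquad z=z_{j,r}.\tag{6}$$
*The sign of $y_{j,r}$ does not depend on $(t,K)$.*

**Proof.** The perturbation multiplies each boundary weight by $e^{O(\epsilon)}$. It therefore does the same to each minor of $(-1)^jA_j$, uniformly in $n$ and $t$. The spectral radius of a nonnegative matrix is monotone in its entries. Applying this to exterior powers shows that $x_{j,1}+\dots+x_{j,r}$ changes by $O(\epsilon)$, which gives the bounds.

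The two derivatives of $A_j$ are $-(\delta_{j+1}/\delta_j)\,b_jb'_{j+1}$ and $-b_{j+1}b_j'$. If $E_r$ is the spectral projector of $A_j$ for $z$, then
$$y_{j,r}=-\frac{\delta_{j+1}}{\delta_j\,z}\,b'_{j+1}E_rb_j,\qquad y'_{j,r}=-\frac1z\,b_j'E_rb_{j+1}.\tag{7}$$
The determinant formula for rank one perturbations gives
$$b_j'E_rb_j=-\frac{p_{j-1}(z)}{p_j'(z)},\qquad b'_{j+1}E_rb_{j+1}=\frac{p_{j+1}(z)}{p_j'(z)}.\tag{8}$$
Since $E_r$ has rank one, (6) follows. The zeros of $p_{j\pm1}$ have the sign opposite to $z$, so $y_{j,r}$ never vanishes. The parameter space is connected, so its sign is constant. $\square$

### 3.2 The Jacobian

Identities between volume forms are meant up to sign. The Haar form $dM$ on isometries is the exterior product of the entries of $M^{-1}dM$ above the diagonal. Write $A^+,D^+$ for the entries of $A,D$ strictly above the diagonal. The next lemma is the version for many bonds of the computation behind the basic identity.

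**Lemma 3.3.** *At the point $M(t)$, the Haar form equals $dt\wedge dA^+\wedge dD^+$.*

**Proof.** We use induction on $n$, allowing the signs of the input and output forms to differ. The case $n=0$ is the definition.

The Haar form is the area form of the first row, which lies on a quadric, times the Haar form of the isometry that remains when this row is removed. At $M(t)$ the $t_{1i}$ are hyperbolic polar coordinates of the first row. The area form is therefore
$$\prod_i s_{1i}^{\,i-1}\,dt_{1i}\ \wedge\ \prod_{k>1}dA_{1k}.$$
The remaining isometry is that of rings $2,\dots,n$. If $\widetilde D$ is its wire block, then $D=\widetilde DD_1$, where $D_1$ is lower triangular with diagonal $(s_{1i})$. Hence $dD^+=\prod_i s_{1i}^{\,i-1}\,d\widetilde D^+$, and the two products cancel. $\square$

Let $\mathcal I$ be the set of pairs $(j,r)$ such that $0<j<m/2$, or $j=m/2$ and $x_{j,r}>0$. Write $p=p_{m/2}$.

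**Proposition 3.4.** *There is a vector $w\in\mathbb R^{m(m-1)/2}$, polynomial in the entries of $K_0DK$ and in the $\delta_j^{-1}$, with the following properties. Outside a null set, the map*
$$(t,K)\mapsto\big((x_{0,k})_k,\ (x_{j,r},\log|y_{j,r}|)_{\mathcal I},\ w\big)$$
*is injective, and*
$$dt\,dK=\frac{\prod_{0\le j<m/2}|\det A_j|}{\delta_1\cdots\delta_{m/2}\prod_iD_{ii}^{m-i}}\ \frac{dw\,\prod_k dx_{0,k}\,\prod_{\mathcal I}dx_{j,r}\,d\log|y_{j,r}|}{|p(1)\,p(-1)|^{1/2}}.\tag{9}$$

**Proof.** Let $\Delta_j$ be the Vandermonde determinant of the eigenvalues of $A_j$, and discard the null set $\Delta_0=0$. Let $O$ be an isometry of $\mathbb R^n$. We compute the Haar form at $N=O\widehat MO^{-1}$ in two ways.

*First computation.* An infinitesimal conjugation by $X$ changes $A^+$ by $[X,A]^+$. This is a triangular function of $X^+$ with determinant $\Delta_0$. An infinitesimal change $X'$ of $K$ changes $D^+$ by $(DX')^+$. By Lemma 3.3,
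$$dN=\Delta_0\prod_iD_{ii}^{m-i}\ dt\,dK\,dO.\tag{10}$$

*Second computation.* Eliminating the pivot $v_1$ leaves an isometry $N_1$ of $\langle v_1,v_m\rangle^\perp$. Let $\mathbf b$ and $\delta_1\mathbf b'$ be the parts of the pivot column and row in this subspace. The column $Nv_1$ lies on the null cone, whose invariant form is $d\mathbf b\,d\delta_1/\delta_1$. The stabilizer of $v_1$ has Haar form $d\mathbf b'\,dN_1$. Repeating this $m/2$ times gives
$$dN=\frac{dw}{\delta_1\cdots\delta_{m/2}}\ dA_{m/2}\prod_{j=1}^{m/2}db_j\,db'_j.$$
Here $w$ collects the pivots and the wire parts of the vectors $\mathbf b,\mathbf b'$, and $dA_{m/2}$ is a Haar form.

Given $A_j$, write $b_j,b_j'$ in an eigenbasis. By (8), the products $b_{j,r}b'_{j,r}$ are the residues of $-p_{j-1}/p_j$. Their Jacobian with respect to the zeros of $p_{j-1}$ is $\Delta_{j-1}/\Delta_j$. Thus
$$db_j\,db_j'=\frac{\Delta_{j-1}}{\Delta_j}\,|\det A_{j-1}|\prod_r dx_{j-1,r}\,d\log|b_{j,r}|.$$
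We use this successively for $j=m/2,\dots,1$. When $j<m/2$, formula (7) allows us to replace $d\log|b_{j,r}|$ by $d\log|y_{j,r}|$.

When $j=m/2$, the roots form $n/2$ pairs $\pm x_r$, and the eigenvectors form hyperbolic pairs. Weyl's integration formula reads
$$dA_{m/2}\wedge d\vartheta=\Delta_{m/2}\prod_{x_r>0}\frac{dx_r}{2\sinh x_r}\wedge dO,$$
where $d\vartheta$ is the Haar form of the centralizing torus. At this last step, the fact that the matrix is an isometry gives $\delta_{j+1}b'_{j+1}=-\eta(b_j,A_j\,\cdot\,)/\delta_j$. So (7) becomes $y_{j,r}=b_{j,r}b_{j,-r}/\delta_j^2$. The torus scales these two factors inversely. Hence $\prod d\log|b_{j,\pm r}|=\prod d\log|y_{j,r}|\wedge d\vartheta$.

The Vandermonde determinants now telescope to $\Delta_0$. Also $\prod2\sinh x_r=|p(1)p(-1)|^{1/2}$. Comparison with (10) gives (9).

*Injectivity.* The signs of the $y_{j,r}$ are fixed, so (7) and (8) recover $\widehat M$ up to conjugation by some $O$. The product $DK$ determines $K$, because a triangular isometry with positive diagonal is the identity. The ordered distinct diagonal of $A$ forces $O$ to be triangular, and hence a diagonal matrix of signs. The last column of $B$ is positive, so $O=1$. Finally $M(t)$ determines $t$, one ring at a time. $\square$

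## 4 The entropy inequality

### 4.1 Fixed width

Fix $m$, choose $K$ uniformly in $\mathcal K$ independently of $t$, and let $n\to\infty$. By (5) and Lemma 2.2(2), the upper tails of the empirical laws of the roots are uniformly integrable. By Lemma 3.1 so are the lower tails. Formula (5) identifies their Stieltjes transforms in the limit. Hence they converge almost surely, with their first absolute moments, to deterministic laws $\rho_j$.

Lemmas 2.2(1) and 3.1 show that $\rho_j=\rho_{m-j}$ is symmetric. Consequently $\log|\det A_j|=o(n)$, and
$$V_j(x)=\int\log\Big(2\cosh\frac{x-y}2\Big)\rho_j(dy)\ \ge\ \frac{|x|}2.$$
For $0<j<m$ define
$$R_j(x)=2\int\log\Big|2\sinh\frac{x-y}2\Big|\,\rho_j(dy)-V_{j-1}(x)-V_{j+1}(x).$$

**Proposition 4.1.** *We have $R_j\ge0$. Let $G_j=G_{m-j}$ be positive, even, continuous and integrable functions with $\log G_j(x)=O(1+|x|)$. Then*
$$m\big(\log N_0-H(\nu)\big)+V_{m/2}(0)\le\frac12\sum_{j=1}^{m-1}\Big(\int G_jR_j\,dx-\int\log G_j\,d\rho_j\Big)+C\log m.\tag{11}$$

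**Proof.** Define $R_j^\epsilon$ by replacing $|2\sinh|$ with $\max(|2\sinh|,\epsilon)$. This function is bounded. The kernels are now Lipschitz, so their empirical integrals converge uniformly. Also $\log\delta_j=o(n)$. By Lemma 3.2, for large $n$,
$$\log C_m-n\big(R_j^\epsilon(x_{j,r})+\epsilon\big)\le\log|y_{j,r}|\le\log C_m.\tag{12}$$

In particular $R_j\ge0$ on the support of $\rho_j$. On each complementary interval $R_j$ is concave and continuous up to the finite endpoints, and it tends to $0$ at an infinite endpoint. So $R_j\ge0$ everywhere.

Next we bound the denominator in (9). By (5), $\log|p(-1)|=nV_{m/2}(0)+o(n)$ and
$$|p(-1)/p(1)|=Z_{m/2}(0)/|Z_{m/2}(\mathrm i\pi)|\ge1.$$
As a function of one coupling, a sum of weights (3) is $e^{-2J}$ times a polynomial of degree at most two in $e^{2J}$. By admissibility, $\mathbb E\log|e^{\pm2J}-\zeta|-\log(1+|\zeta|)$ is bounded uniformly in $\zeta\in\mathbb C$. Reversing the sign of one coupling therefore changes the expected logarithm by at most $C$. Doing this $n$ times gives $\mathbb E\log|p(-1)/p(1)|\le Cn$. By Markov's inequality, with probability at least $1/2$ for large $n$,
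$$|p(1)p(-1)|^{-1/2}\le e^{-nV_{m/2}(0)+Cn}.$$

The first fraction in (9) is $e^{o(n)}$, and $|w|\le e^{o(n)}$. Also $\sum_k|x_{0,k}|\le Cnm$, which confines $(x_{0,k})$ to a set of volume at most $(Cm)^n$.

By self-duality of $\nu_0$, the density of $t$ is
$$\prod_{k,i}N_0^{-1}s_{ki}^{-1/2}\frac{d\nu}{d\nu_0}(J_{ki})=e^{-nm(\log N_0-H(\nu))+o(n)}.$$
All the estimates above hold together on a set of probability at least $1/4$. Its volume for $dt\,dK$ is thus at least $e^{nm(\log N_0-H(\nu))-o(n)}$.

We bound the same volume from above by (9). By (12), integration in $\log|y_{j,r}|$ gives at most the factor $n(R_j^\epsilon+\epsilon)(x_{j,r})$. We may also require on our set that $\sum_r\log G_j(x_{j,r})=n\int\log G_j\,d\rho_j+o(n)$. Since the roots are ordered, a level $0<j<m/2$ contributes at most
$$e^{-n\int\log G_jd\rho_j+o(n)}\,\frac{\big(n\int G_j(R_j^\epsilon+\epsilon)\big)^n}{n!}\le\exp\Big(n\!\int G_j(R_j^\epsilon+\epsilon)-n\!\int\log G_j\,d\rho_j+o(n)\Big).$$
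The middle level has $n/2$ roots on a half-line, and contributes half of this exponent. Letting $n\to\infty$ and then $\epsilon\to0$ gives (11). $\square$

### 4.2 Infinite width

Put $u=x/m$ and $\tau=j/m-1/2$. The functions $V_j(mu)/m$ are convex and $\frac12$-Lipschitz in $u$, and bounded at $u=0$. They are concave in $j$, because $2V_j-V_{j-1}-V_{j+1}\ge R_j\ge0$.

Along a subsequence they therefore converge locally uniformly on the strip $\mathbb R\times(-\frac12,\frac12)$ to a function $W(u,\tau)$. It is even in each variable and satisfies
$$|u|/2\le W(u,\tau)\le|u|/2+W(0,\tau),\qquad W(0,\tau)\to0\ \text{ as }|\tau|\to\tfrac12.\tag{13}$$
Define, as distributions,
$$\rho=W_{uu},\qquad R=-W_{\tau\tau}-\pi^2W_{uu}.$$

Place $\rho_j/m$ and $R_j(x)\,dx/m$ on the line of ordinate $j/m-1/2$, rescale $x$ to $u$, and sum over $0<j<m$. The first sum converges weakly to $\rho$, which is a probability measure with uniform marginal in $\tau$. The second converges to $R$ as a distribution, because $\int_{\mathbb R}\log\coth|x/2|\,dx=\pi^2/2$. Hence $R$ is a nonnegative measure, and the convergence is vague.

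**Proposition 4.2.** *Let $F$ be lower semicontinuous on the strip, with values in $[0,\infty]$, and even in each variable. Suppose that $\int F\,dR$ and $\int\log^+F\,d\rho$ are finite. Then*
$$2\big(\log N_0-H(\nu)+W(0,0)\big)\le\int F\,dR-\int\log F\,d\rho.\tag{14}$$

**Proof.** Let $F_0=(\frac14-\tau^2)/(1+u^2)$. Apply (11) with $G_j(x)=(\varphi+\epsilon F_0)(u,\tau)$, where $\varphi\ge0$ is continuous, even and compactly supported.

Since $0\le V_j(x)-|x|/2\le Cm$, summation by parts gives
$$\sum_j\big(\tfrac14-\tau^2\big)(2V_j-V_{j-1}-V_{j+1})(x)\le C.$$
So $m^{-1}\sum_j\int F_0R_j\,dx\le C$. The logarithmic terms are uniformly integrable, because $\int|x|\,d\rho_j\le Cm$. After division by $m$ we find that the left side of (14) is at most
$$\int\varphi\,dR+C\epsilon-\int\log(\varphi+\epsilon F_0)\,d\rho.$$
Let $\varphi$ increase to $F$, drop $\epsilon F_0$ from the logarithm, and let $\epsilon\to0$. $\square$

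## 5 The optimal test function

The right side of (14) is formally independent of $W$, apart from the term $2W(0,0)$, when
$$F_{\tau\tau}+(\pi^2F+\log F)_{uu}=-2\delta_{(0,0)}.$$
We solve this equation by the classical hodograph method, that is, by constructing the level curves of the solution.

### 5.1 The level curves

Put $\kappa(g)=\pi^2+1/g$. For $l\ge1$, let $f_l$ be the bounded solution on $(0,\infty)$ of
$$f_l''=\pi^2l^2\kappa f_l,\qquad f_l(0)=1.$$
In terms of Whittaker's function, $f_l(g)=\Gamma(1+l/2)\,\mathsf W_{-l/2,\,1/2}(2\pi^2lg)$. The standard expansions (Olver *et al.* (2010), Chapter 13) give
$$\int_\epsilon^\infty\kappa f_l\,dg=-\frac{f_l'(\epsilon)}{\pi^2l^2}=-\log\epsilon-\omega_l+o(1)\qquad(\epsilon\to0),\tag{15}$$
where
$$\omega_l=\log(2\pi^2l)+\psi(1+l/2)+2\gamma-1/l.$$
Here $\psi=\Gamma'/\Gamma$ and $\gamma$ is Euler's constant. As $g\to\infty$,
$$f_1(g)\sim c\,g^{-1/2}e^{-\pi^2g},\qquad -\frac{f_1'(g)}{f_1(g)}=\pi^2+\frac1{2g}+O(g^{-2}).\tag{16}$$

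By the Feynman–Kac formula, $f_l(g)=\mathbb Ee^{-l^2\zeta}$. Here $\zeta=\frac{\pi^2}2\int\kappa(B_s)\,ds$, for a Brownian motion started at $g$ and stopped at $0$. In particular $f_l$ decreases with $l$, and $f_l(g)\le e^{-\pi^2lg}$.

From now on, sums in $l$ run over positive odd integers. Define
$$U(g,\theta)=-\frac2{\pi^2}\sum_l\frac{\cos l\theta}{l^2}f_l'(g),\qquad T(g,\theta)=\frac2\pi\sum_l\frac{\sin l\theta}{l}f_l(g).$$
These functions satisfy
$$U_g=-\pi\kappa T_\theta,\qquad T_g=\pi U_\theta.\tag{17}$$

**Lemma 5.1.** *For each $g>0$, the curve $\theta\mapsto(U,T)$ is simple and positively oriented. It bounds an open set $\Omega_g$ that is relatively compact in the strip and symmetric in both axes. These sets decrease strictly to $\{(0,0)\}$ as $g\to\infty$. The map $(g,\theta)\mapsto(U,T)$ is a diffeomorphism onto $\bigcup_g\Omega_g\setminus\{(0,0)\}$.*

**Proof.** The function $T(g,\cdot)$ is an average of heat evolutions of $\frac12\operatorname{sign}\sin\theta$. So $|T|<\frac12$.

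By Jacobi's product formula, $\sum_le^{-l^2\zeta}\cos l\theta$ is $\cos\theta$ times a positive function. The same is then true of $T_\theta$ and of $U=\pi\int_g^\infty\kappa T_\theta$. Hence the right half of the curve is a graph over the $\tau$ axis, and $T_g=\pi U_\theta<0$ at $\theta=\pi/2$.

By (17), the Jacobian $U_gT_\theta-U_\theta T_g=-\pi\kappa T_\theta^2-\pi U_\theta^2$ is negative everywhere. The graphs therefore move strictly inward as $g$ increases. $\square$

Define
$$G(u,\tau)=\sup\{g:(u,\tau)\in\Omega_g\},$$
with $\sup\emptyset=0$. Then $\{G>g\}=\Omega_g$, so $G$ is lower semicontinuous.

We have $U(g,0)\ge2\int_g^\infty\kappa f_1$. By (15) and (16), there is an absolute constant $c>0$ such that
$$G(u,0)\ge c\log(2/|u|)\qquad(|u|\le1).\tag{18}$$

### 5.2 The value of the test function

**Proposition 5.2.** *The integrals $\int G\,dR$ and $\int|\log G|\,d\rho$ are finite, and*
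$$\int G\,dR-\int\log G\,d\rho\le2W(0,0)+2\log N_0.\tag{19}$$

**Proof.** Put $\Phi(g)=\frac1\pi\int_0^{2\pi}W(U,T)\,d\theta$. If $W$ is smooth, (17) and Green's formula give
$$\Phi'(g)=\oint_{\partial\Omega_g}\big(W_\tau\,du-\kappa(g)W_u\,d\tau\big)=R(\Omega_g)-\frac{\rho(\Omega_g)}g.$$
By mollification the integrated identity holds for our $W$, since $R$ and $\rho$ charge only countably many of the curves.

As $g\to\infty$, we have $\Phi(g)\to2W(0,0)$, and $\rho(\Omega_g)\le2T(g,\pi/2)$ decays exponentially. In particular $\int\log^+G\,d\rho<\infty$. Integrating from $\epsilon$ to $\infty$ gives
$$\int(G-\epsilon)^+\,dR-\int\log\max(G,\epsilon)\,d\rho=2W(0,0)-\Phi(\epsilon)-\log\epsilon.\tag{20}$$

Let $\chi(l)=(-1)^{(l-1)/2}$, so that $\sum\chi(l)/l=\pi/4$. Since $W\ge|u|/2$,
$$\Phi(\epsilon)+\log\epsilon\ge\frac1{2\pi}\int_0^{2\pi}|U|\,d\theta+\log\epsilon=\frac4\pi\sum_l\frac{\chi(l)}l\,a_l(\epsilon),$$
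where $a_l(\epsilon)=\int_\epsilon^\infty\kappa f_l+\log\epsilon$. We have $0\le a_l-a_{l+2}\le\omega_{l+2}-\omega_l=O(1/l)$. Grouping the terms in pairs therefore makes the series uniformly convergent. By (15) its limit is $-\frac4\pi\sum\chi(l)\omega_l/l$.

To evaluate this limit we use Malmsten's formula
$$\frac4\pi\sum_l\frac{\chi(l)\log l}l=4\log\Gamma(\tfrac14)-\gamma-2\log2-3\log\pi.$$
We also use the integral representation of $\psi$, which gives
$$\sum_l\frac{\chi(l)}l\big(\psi(1+\tfrac l2)+\gamma\big)=-\int_0^1\frac{\log(1-y^2)}{1+y^2}\,dy=\sum_l\frac{\chi(l)}{l^2}-\frac\pi4\log2.$$
Together they yield
$$\frac4\pi\sum_l\frac{\chi(l)\,\omega_l}l=4\log\Gamma(\tfrac14)-2\log2-\log\pi=2\log N_0.$$
Both terms on the left of (20) increase as $\epsilon\downarrow0$. Monotone convergence ends the proof. $\square$

The constants in (14) and (19) are the same. Subtracting, we obtain
$$\int(G-F)\,dR-\int\log\frac GF\,d\rho\le2H(\nu)\tag{21}$$
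for every $F$ as in Proposition 4.2.

## 6 The logarithmic corrections

### 6.1 The correlation length

We use the Simon–Lieb inequality (Lieb (1980)) in the following form. Suppose that $\Lambda$ contains $a$ and is joined to the rest of the graph only at the sites of $\partial\Lambda$. If $b$ is not in $\Lambda\setminus\partial\Lambda$, then
$$\langle\sigma_a\sigma_b\rangle\le\sum_{a'\in\partial\Lambda}\langle\sigma_a\sigma_{a'}\rangle_\Lambda\,\langle\sigma_{a'}\sigma_b\rangle.$$
The next lemma shows that a positive mass creates a crease in $W$.

**Lemma 6.1.** *If $0<\mu\le\mu(\nu)$, then $R\big([-\mu/40,\mu/40]\times\{0\}\big)\ge\mu^2/100$.*

**Proof.** *Good rows.* On $\mathbb Z^2$, the function $d(a,b)=-\log\langle\sigma_a\sigma_b\rangle$ satisfies the triangle inequality. It is at most the sum of $\log\coth J_e$ along any path from $a$ to $b$, and these summands have an exponential moment. Its time constant is a seminorm with the symmetries of the lattice, so it is at least $\mu\|\cdot\|_\infty$.

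Apply the subadditive theorem to the finitely many pairs of a net of mesh $\epsilon\ell$. Use the path bound to pass from arbitrary sites to the net. With probability tending to one, we get $d(a,b)\ge\frac34\mu\ell$ for all pairs at distance $\ell$ in a box of side $C\ell$.

On the infinite cylinder take $\ell=\lfloor m/5\rfloor$. The lattice box $\Lambda(a)$ of radius $\ell$ around $a$ does not wrap around. Call a row *good* if each of its sites $a$ satisfies
$$\sum_{a'\in\partial\Lambda(a)}\langle\sigma_a\sigma_{a'}\rangle_{\Lambda(a)}\le e^{-\mu m/10}.$$
By Griffiths' inequality and the ergodic theorem, the density of bad rows tends to zero as $m\to\infty$.

*Decay along the cylinder.* Apply the Simon–Lieb inequality at rows spaced $m/2$ apart. Each step contributes a factor at most $me^{-\mu m/10}$ if it starts from a good row, and at most $m$ otherwise. By Lemma 2.1,
$$V_{m/2}(0)-V_{m/2+1}(0)\ge\mu/5-o(1).$$
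Concavity and symmetry then give
$$W(0,\tau)\le W(0,0)-\mu|\tau|/5.\tag{22}$$

*Decay around the cylinder.* For each bad row $k$, lower $J_{k1}$ so that $1-e^{-2J_{k1}}\le e^{-\mu m/10}$. In the random-cluster model, $\mathcal Z^-/\mathcal Z$ is the probability that no open cycle uses an odd number of edges of wire 1.

Such a cycle contains an edge $(k,1)$ and joins its endpoint $a$ in row $k$ to $\partial\Lambda(a)$. For each $k$, this increasing event has probability at most $2me^{-\mu m/10}$. By the FKG inequality, for large $m$,
$$-\log(\mathcal Z^-/\mathcal Z)\le4nme^{-\mu m/10}.$$
Let $x_r$ be the roots in the factorization of $Y$. By Lemma 2.1, $\prod_r\tanh|x_r/2|=(\mathcal Z^-/\mathcal Z)^2$. Since $-\log\tanh|x/2|\ge2e^{-|x|}$, at most $4nme^{-\mu m/20}$ roots satisfy $|x_r|\le\mu m/20$.

Now restore the lowered couplings one at a time. Fix $z=e^{-x}$ in the upper half-plane. As a function of one parameter $t$, the quantity $e^tY$ is a polynomial of degree at most two in $e^t$, and it does not vanish for $t>0$. Its argument $\sum_r\arg(1+e^{x_r}z)$ therefore varies by at most $2\pi$. Letting $z$ approach the negative axis shows that the number of roots in an interval changes by at most 4.

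By Lemma 2.2, the roots of $Y$ have limiting law $\rho_{m/2}$. It follows that $\rho_{m/2}\big((-\mu m/20,\mu m/20)\big)\to0$. So the even function $W(\cdot,0)$ is constant on $[-\mu/20,\mu/20]$.

*The crease.* Let $|u|\le\mu/40$. Since $W(2u,\tau)\le W(2u,0)=W(0,0)$, convexity in $u$ and (22) give
$$W(u,\tau)\le\tfrac12W(0,\tau)+\tfrac12W(2u,\tau)\le W(u,0)-\mu|\tau|/10.$$
Thus $-W_\tau$ jumps by at least $\mu/5$ across a segment of length $\mu/20$. The measure $\rho$ does not charge this segment, which proves the lemma. $\square$

**Theorem 6.2.** *There is an absolute constant $C$ such that, for every admissible law $\nu$ with $\mu(\nu)>0$, the number $\mu=\min(\mu(\nu),1)$ satisfies*
$$\mu^2\log(2/\mu)\le C\,H(\nu).$$

**Proof.** Take $F=G\,\mathbf 1_{\{\tau\ne0\}}$ in (21). It is lower semicontinuous and equals $G$ almost everywhere for $\rho$. Therefore
$$\int_{\{\tau=0\}}G\,dR\le2H(\nu).$$
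By Lemma 6.1 and (18), the left side is at least $c\,\mu^2\log(2/\mu)/100$. $\square$

**Corollary 6.3.** *We have $\xi(1)=\infty$. There is $c>0$ such that, for $\beta\ne1$ close to $1$,*
$$\xi(\beta)\ge c\,|\beta-1|^{-1}\,\big|\log|\beta-1|\big|^{1/2}.$$

**Proof.** In the variable $t=2J$,
$$\frac{d\nu_\beta}{d\nu_0}=\frac1\beta\Big(\frac{\sinh t}{\sinh(t/\beta)}\Big)^{1/2}.$$
So $\nu_\beta$ is admissible, and
$$H(\nu_\beta)=-\log\beta+\frac12\,\mathbb E_{\nu_0}\log\frac{\sinh\beta t}{\sinh t}.$$
The last term is concave in $\beta$. Its derivative at $1$ equals $1$, because $H(\nu_\beta)$ is minimal there. Hence
$$H(\nu_\beta)\le\beta-1-\log\beta=O\big((\beta-1)^2\big).$$
Duality preserves $\nu_0$, so it preserves admissibility and $H$. Apply Theorem 6.2 to $\nu_\beta$ and to $\nu_\beta^*$. $\square$

### 6.2 The critical Lyapunov spectrum

Consider the blocks $A,B,B',D$ of a single ring, so that $A$ is a number. Closing the ring antiperiodically gives the $m\times m$ matrix $\mathbf F=D-B'(1+A)^{-1}B$. It is the free-fermion form of the Ising transfer operator, and it changes $\eta$ into $-\eta$. The Lyapunov exponents of the product of these matrices are therefore $\pm\lambda_1,\dots,\pm\lambda_{m/2}$, with $0\le\lambda_1\le\dots\le\lambda_{m/2}$.

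**Theorem 6.4.** *Let $\nu=\nu_0$ and $0<\tau<1/2$. As $m\to\infty$ through multiples of 4, $\lambda_{\lfloor\tau m\rfloor}$ converges to the number $\lambda(\tau)$ given parametrically by*
$$\tau=T(g,\pi/2),\qquad\lambda=U(g,0),\qquad 0<g<\infty.$$
*In particular (2) holds.*

**Proof.** For even $j$, the transfer matrix of one ring in $Z_j(0)$ is $(1+A)\wedge^j\mathbf F$, by the Schur complement formula. So $V_j(0)-V_0(0)$ is the sum of the $j$ largest exponents. By concavity, it is enough to show that $-W_\tau(0,\tau)=\lambda(\tau)$ for every subsequential limit $W$.

Here $H(\nu)=0$. In (21) take $F=G(1+\epsilon\varphi)$, with $\varphi$ continuous, even and compactly supported, and with $\epsilon$ small of either sign. This gives $G\,dR=d\rho$. Hence
$$W_{\tau\tau}+\kappa(G)\,W_{uu}=0\quad\text{on }\ \bigcup_g\Omega_g\setminus\{(0,0)\}.$$
By elliptic regularity $W$ is smooth there. Regard $W_u$ and $W_\tau$ as functions of $(g,\theta)$. The chain rule and (17) give
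$$\partial_gW_\tau=-\pi\kappa\,\partial_\theta W_u,\qquad\partial_gW_u=\pi\,\partial_\theta W_\tau.$$
The Fourier coefficient of $W_u$ of any order $l$ is thus a bounded solution of $f''=\pi^2l^2\kappa f$. It is determined by its limit at $g=0$.

For almost every $\theta$, as $g\downarrow0$, $|U|$ increases and $|T|\to\frac12$. By (13) and convexity, $W_u\to\frac12\operatorname{sign}\cos\theta$. It follows that $W_u=T(g,\theta+\pi/2)$.

By symmetry $W_\tau$ vanishes at $\theta=0$, so $W_\tau=U(g,\theta+\pi/2)$. At $\theta=\pi/2$ this is the stated formula.

Finally, the terms with $l\ge3$ are exponentially smaller than those with $l=1$. By (16),
$$\frac{\lambda}{\pi\tau}=1+\frac1{2\pi^2g}+O(g^{-2}),\qquad\pi^2g\sim\log\frac1\tau,$$
which is (2). $\square$

**Comments.** By Jensen's inequality, Corollary 6.3 also holds for the correlation length of the averaged two-point function. Theorem 6.2 is not limited to changes of temperature. Any admissible perturbation of $\nu_0$ with small entropy $\delta^2$ has mass $O\big(\delta/\sqrt{\log(1/\delta)}\big)$.

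We have not proved the upper bound in (1), and we have not treated critical laws other than $\nu_0$. The upper bound would require showing that a fixed proportion of $H(\nu_\beta)$ is spent on the crease of Lemma 6.1.
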